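# Sharp lifespan estimate for planar shock fronts of the unsteady potential flow equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long a planar shock of the potential flow equation in $\mathbb R^n$ survives a compactly supported perturbation of size $\epsilon$. For a shock of any strength, the solution keeps a single smooth front up to time $c\epsilon^{-2}$ if $n=2$, up to time $\exp(c/\epsilon)$ if $n=3$, and for all time if $n\ge4$. The first two bounds are optimal up to the value of $c$. Global existence was previously known for $n\ge 5$. The main step is an energy identity for the Lorentz boost normal to the front, which shows that the perturbation is small along the rays that graze the shock.

## 1. Introduction

We study the lifespan of shock solutions of the unsteady potential flow equations in $\mathbb R^n$, $n\ge2$:
$$
\partial_t\rho+\nabla\cdot(\rho\nabla\Phi)=0,\qquad \partial_t\Phi+\tfrac12|\nabla\Phi|^2+\frac{\rho^{\gamma-1}}{\gamma-1}=b. \tag{1.1}
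$$
Here $\Phi$ is the velocity potential, $\rho>0$ the density, $\gamma>1$ the adiabatic index and $b$ the Bernoulli constant. The sound speed is $\rho^{(\gamma-1)/2}$.

Write $x=(x',x_n)$. A *single-shock solution* consists of a smooth front $x_n=\sigma(t,x')$ and solutions $\Phi^\pm$ of (1.1), smooth on $\{\pm(x_n-\sigma)\ge0\}$, whose jumps across the front satisfy
$$
[\Phi]=0,\qquad [\rho]\,\partial_t\sigma+[\rho\nabla'\Phi]\cdot\nabla'\sigma-[\rho\,\partial_n\Phi]=0. \tag{1.2}
$$
After a Galilean transformation, every planar Lax shock has the form
$$
\sigma=0,\qquad \Phi^\pm=q_\pm x_n,\qquad \rho_-q_-=\rho_+q_+,\qquad q_->c_-,\qquad 0<q_+<c_+, \tag{1.3}
$$
where $\rho_\pm$ and $c_\pm$ are the densities and sound speeds of the two states. Bernoulli's law gives $c_-<c_+$, and hence $q_->q_+$. We perturb (1.3) by prescribing
$$
\sigma=\sigma_0,\qquad \Phi^\pm=q_\pm x_n+\phi_0^\pm,\qquad \partial_t\Phi^\pm=\phi_1^\pm\qquad\text{at }t=0, \tag{1.4}
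$$
where $\sigma_0,\phi_0^\pm,\phi_1^\pm$ are smooth and supported in the ball of radius $R$ about the origin.

The data are called *compatible* if (1.1), (1.2) can be solved to infinite order at $t=0$. This is necessary for a single-shock solution. It is automatic if $\sigma_0=0$ and the $\phi_j^\pm$ vanish near $x_n=0$. We denote by $|\mathrm{data}|_k$ the sum of the $C^k$ norms of $\sigma_0,\phi_0^\pm,\phi_1^\pm$.

### 1.1 Review of the literature

#### 1.1.1 Flows without a front

Near a constant state, (1.1) is a quasilinear wave equation that violates the null condition. By John and Klainerman [8] and Klainerman [9] (see also [7]), compactly supported data of size $\epsilon$ give a smooth solution up to the time
$$
T_\epsilon=\begin{cases}c_0\,\epsilon^{-2},&n=2,\\ \exp(c_0/\epsilon),&n=3,\\ \infty,&n\ge4,\end{cases} \tag{1.5}
$$
for some $c_0>0$. For $n=2,3$, singularities do form. We refer to Sideris [17], Rammaha [16] and Alinhac [1], and for recent developments to [10, 11, 19].

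#### 1.1.2 Flows with a front

When a shock is present, most of the theory is local in time. Table 1 lists the results closest to ours.

*Table 1. Multidimensional shock fronts.*

| Author | Setting | Result |
|---|---|---|
| Majda [14] | uniformly stable shocks of systems | local existence |
| Majda and Thomann [15] | potential flow | local existence |
| Fang, Huang, Xiang and Xiao [3] | normal shock meeting a wall, $n=3$ | local existence |
| Godin [5] | perturbed planar shocks, second order equations | long time existence, global for $n\ge5$ |
| Lai, Xiang and Zhou [12] | two planar shocks, isothermal Euler | $T\le C\epsilon^{-2}$ for $n=2$, $T\le e^{C/\epsilon}$ for $n=3$ |
| Godin [6]; Li, Witt and Yin [13] | special domains; expanding piston | global existence |
| Ginsberg and Rodnianski [4] | two weak, nearly spherical shocks, $n=3$ | global existence |

The results in the last two rows rely on the special geometry of the flow and do not apply to (1.3). For planar fronts, the accounts in [12, 13] record global existence only for $n\ge5$. To our knowledge, the lower bound (1.5) has remained open for $n=2,3,4$. We prove it here.

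There are two main difficulties. First, the front breaks Lorentz invariance. The Lorentz fields tangent to it are those of $n-1$ space dimensions. They give only the uniform decay rate $t^{-(n-2)/2}$, which is integrable exactly when $n\ge5$. We introduce a weight $\theta$ that measures the distance to the *glancing set*, where the sound cone meets the front. We show that the loss is a factor $\theta^{-1/2}$, and that a single bound for $\|\theta^{-1}\partial u\|_{L^2}$ compensates for it at every order of differentiation. Here $u$ is the perturbation of the potential.

Second, that bound requires an energy estimate for the normal boost $L_nu$, and $L_n$ preserves neither the boundary nor the boundary condition. We use a multiplier, in general not timelike, for which the dangerous part of the boundary flux of $L_nu$ is an exact second derivative along the scaling field. With the energies defined in Section 3, the argument runs as follows:
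$$
E_N+A\le M\epsilon\ \overset{\S4}{\Longrightarrow}\ \text{decay at the rate }t^{-\frac{n-1}2}\ \overset{\S5}{\Longrightarrow}\ E_N+D_N\lesssim\epsilon\ \overset{\S6}{\Longrightarrow}\ A\lesssim\epsilon .
$$

**Theorem 1.1.** *Let $n\ge2$, $\gamma>1$ and $R>0$, and fix a shock (1.3). There are an integer $k$ and constants $\epsilon_0,c_0,C>0$ with the following property. If the data (1.4) are compatible and $|\mathrm{data}|_k\le\epsilon\le\epsilon_0$, then a single-shock solution exists for $0\le t<T_\epsilon$, with $T_\epsilon$ given by (1.5). It satisfies*
$$
|\partial(\Phi^\pm-q_\pm x_n)|+|\partial\sigma|\le C\epsilon(1+t)^{-\frac{n-1}2},\qquad \int_0^{T_\epsilon}\!\!\int_{\mathbb R^{n-1}}|\partial\sigma|^2\,dx'dt\le C\epsilon^2, \tag{1.6}
$$
*where $\partial$ is the space-time gradient.*

Define the lifespan $T_{\max}$ as the supremum of those $T$ for which there is a single-shock solution on $[0,T]$ with $\partial_t\sigma\le q_++c_+$. The last condition says that the front is not swept downstream faster than sound. The solutions of Theorem 1.1 satisfy it, so $T_{\max}\ge T_\epsilon$.

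**Theorem 1.2.** *Let $n\in\{2,3\}$, and let $\varphi_0,\varphi_1\in C_c^\infty(\{x_n>0\})$ satisfy*
$$
\int\big((c_+-q_+)\varphi_0+x_n\varphi_1\big)\,dx<0. \tag{1.7}
$$
*Take $\sigma_0=0$, $\phi_j^-=0$ and $\phi_j^+=\epsilon\varphi_j$. For small $\epsilon>0$, we have $T_{\max}\le C\epsilon^{-2}$ if $n=2$, and $T_{\max}\le\exp(C/\epsilon)$ if $n=3$.*

**Remark 1.1.** In the class of single-shock solutions, the planar shock is therefore globally stable if and only if $n\ge4$. In that case the front returns to its original position: $\sigma(t,\cdot)$ is supported in $|x'|\le C(1+t)$, so (1.6) gives $|\sigma|\le C\epsilon(1+t)^{-(n-3)/2}$.

**Remark 1.2.** The main contribution is Theorem 1.1. Theorem 1.2 adapts the known averaging method of [11, 16, 17, 19] and is included to show optimality. Both theorems concern potential flow. We make no claim about the full Euler system, in which a curved shock creates vorticity.

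Section 2 reduces the problem to a wave equation in a half-space and proves the weighted inequalities. Section 3 sets up the bootstrap argument, and Section 4 estimates the nonlinear terms. Sections 5 and 6 bound the main energy and the energy of the normal boost. Section 7 proves Theorem 1.2. Two Hardy inequalities are recorded in the appendix.

## 2. Preliminaries

### 2.1 Reformulating as a wave equation in a half-space

The shock absorbs the upstream perturbation in finite time, as we show in Section 3.1. So suppose for now that $\Phi^-=q_-x_n$. Put
$$
d=q_--q_+,\qquad \beta=\sqrt{1-q_+^2/c_+^2},\qquad \Phi^+=q_+x_n-d\,\psi .
$$
The condition $[\Phi]=0$ says that $x_n+\psi=0$ on the front. The second condition in (1.2) then reads
$$
(\rho^+-\rho_-)\psi_t+(\rho^+\nabla\Phi^+-\rho_-q_-e_n)\cdot(e_n+\nabla\psi)=0,
$$
where $\rho^+$ is the density determined by $\Phi^+$. We have $\rho_+-\rho_-=\rho_+d/q_-$, and Bernoulli's law gives
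$$
\rho^+-\rho_+=\rho_+d\,c_+^{-2}(\psi_t+q_+\psi_n)+O(|\partial\psi|^2).
$$
After division by $\rho_+d$, the jump condition becomes
$$
\Big(\frac1{q_-}+\frac{q_+}{c_+^2}\Big)\psi_t-\beta^2\psi_n=O(|\partial\psi|^2), \tag{2.1}
$$
with a smooth function of $\partial\psi$ on the right.

We apply the partial hodograph transformation of [15]. Take $z=x_n+\psi$ as a new coordinate and set $u(t,x',z)=\psi(t,x)$. Then $x_n=z-u$, the downstream region is $z>0$, and $\sigma=-u|_{z=0}$. The chain rule gives
$$
\partial\psi=\frac{\partial u}{1-u_z},\qquad \partial_\alpha\partial_{\alpha'}\psi=\frac{J_\alpha^\mu J_{\alpha'}^\nu\,\partial_\mu\partial_\nu u}{1-u_z},\qquad J_\alpha^\mu=\delta_\alpha^\mu+\delta^\mu_n\partial_\alpha\psi .
$$
Hence $u$ solves a homogeneous second order equation whose coefficients depend only on $\partial u$. At $\partial u=0$, the operator is $(\partial_t+q_+\partial_z)^2-c_+^2(\Delta'+\partial_z^2)$.

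Finally, set
$$
\tilde x'=x',\qquad \tilde x_n=\frac z\beta,\qquad \tilde t=\ell+\text{const},\qquad \ell=c_+\beta t+\frac{q_+}{c_+}\tilde x_n . \tag{2.2}
$$
Then
$$
\partial_t+q_+\partial_z=\beta^{-1}(c_+\partial_{\tilde t}+q_+\partial_{\tilde x_n}),\qquad c_+\partial_z=\beta^{-1}(q_+\partial_{\tilde t}+c_+\partial_{\tilde x_n}).
$$
The linear operator becomes $c_+^2\Box$, and the operator on the left of (2.1) becomes $\frac{c_+\beta}{q_-}(\partial_{\tilde t}-\frac{q_-}{c_+}\partial_{\tilde x_n})$. Dropping the tildes, we arrive at
$$
\boxed{\begin{aligned}\Box_gu&:=g^{\mu\nu}(\partial u)\partial_\mu\partial_\nu u=0&&\text{in }x_n>0,\\ Bu&:=\partial_tu-\kappa\,\partial_nu=h(\partial u)&&\text{on }x_n=0,\end{aligned}} \tag{2.3}
$$
with $\kappa=q_-/c_+$. We will use only that $g$ and $h$ are smooth near $0$ and that
$$
\kappa>0,\qquad g^{\mu\nu}=g^{\nu\mu},\qquad g^{\mu\nu}(0)\partial_\mu\partial_\nu=\Box=\partial_t^2-\Delta,\qquad h(p)=O(|p|^2). \tag{2.4}
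$$
Below, $r=|x|$ and $\|\cdot\|$ is the norm of $L^2(\mathbb R^n_+)$. Integrals in $dx'$ are taken over $x_n=0$.

#### 2.1.1 Local theory for the reformulated problem

We quote the local theory of Majda and Thomann [15] in the form it takes for small smooth data. Part (ii) concerns the fixed boundary problem to which they reduce part (i). The prescribed time intervals are obtained by the scaling $\Phi\mapsto a^{-1}\Phi(at,ax)$. The uniform stability hypothesis holds by (2.7) below. This is the only result on shock fronts that we use without proof.

**Theorem 2.1 (Local well-posedness).**

(i) *For each $j\ge2$ there is an integer $k$ such that the following holds for every $R,\tau>0$. If the data (1.4) are compatible and $|\mathrm{data}|_k\le\epsilon$ with $\epsilon$ small enough, there is a unique single-shock solution on $[0,\tau]$. It differs from (1.3) by $O(\epsilon)$ in $C^j$. It equals (1.3) for $|x|\ge R+Kt$, where $K$ depends only on (1.3).*

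(ii) *Assume (2.4). There are $s_0$ and $\delta>0$ such that smooth, compactly supported, compatible data for (2.3) with $\|\partial u(t_1)\|_{H^{s_0}}\le\delta$ give a unique smooth solution on $[t_1,t_1+1]$. Its support is compact.*

#### 2.1.2 The energy identity and the evolution of the support

For a constant $a$ and a smooth function $\phi$, compactly supported in $x$, put
$$
X=\partial_t-a\,\partial_n,\qquad P^\alpha=g^{\alpha\nu}\partial_\nu\phi\,X\phi-\tfrac12X^\alpha g^{\mu\nu}\partial_\mu\phi\,\partial_\nu\phi .
$$

**Lemma 2.1.** *If $|\partial u|$ is small, then*
$$
\frac d{dt}\int P^0dx=\int P^ndx'+\int\big(X\phi\,\Box_g\phi+O(|\partial^2u||\partial\phi|^2)\big)dx, \tag{2.5}
$$
*where*
$$
\begin{aligned}P^0&=\tfrac12|\partial\phi|^2-a\phi_t\phi_n+O(|\partial u||\partial\phi|^2),\\ P^n&=-\phi_t\phi_n+\tfrac a2\big(\phi_t^2+\phi_n^2-|\nabla'\phi|^2\big)+O(|\partial u||\partial\phi|^2).\end{aligned} \tag{2.6}
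$$
*For $a=a_0:=\kappa/(1+\kappa^2)$, there are $c,C>0$ such that*
$$
P^0\sim|\partial\phi|^2,\qquad P^n\le-c|\partial\phi|^2+C|B\phi|^2. \tag{2.7}
$$

*Proof.* Since $X$ has constant coefficients, $\partial_\alpha P^\alpha-X\phi\,\Box_g\phi$ contains only terms in which $g$ is differentiated. This gives (2.5), and (2.6) follows from (2.4). The first part of (2.7) holds because $a_0\le\frac12$. For the second, substitute $\phi_t=\kappa\phi_n+B\phi$. The principal part of $P^n$ becomes
$$
-\tfrac\kappa2\phi_n^2-\tfrac{a_0}2|\nabla'\phi|^2+O(|B\phi||\partial\phi|).
$$
Since $\phi_t^2\lesssim\phi_n^2+|B\phi|^2$, Young's inequality finishes the proof. ∎

**Lemma 2.2.** *Let $u$ be a smooth solution of (2.3) on $[t_0,T]$ with compact support. If its data vanish for $r\ge t_0-1$, then $u$ is supported in $\mathcal C=\{x_n\ge0,\ r\le t-1\}$.*

*Proof.* Fix $K>1$ and let $\mathcal W=\{r\ge t_0-1+K(t-t_0)\}$. Let $t_1$ be the largest time such that $\partial u=0$ in $\mathcal W\cap\{t\le t_1\}$, and suppose $t_1<T$.

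For $t$ close to $t_1$, $|\partial u|$ is arbitrarily small in $\mathcal W$. Then the lateral boundary of $\mathcal W$ is spacelike for $g$, and $\partial_t-a_0\partial_n$ is timelike. Also $P^n\le0$ on $\mathcal W\cap\{x_n=0\}$ for $\phi=u$, by (2.7) and (2.4). When $\partial_\alpha P^\alpha$ is integrated over $\mathcal W$, both boundary fluxes therefore have the good sign. Gronwall's inequality gives $\partial u=0$ in $\mathcal W$ slightly beyond $t_1$, a contradiction. Now let $K\downarrow1$. ∎

### 2.2 Vector fields and commutators

Let $S=t\partial_t+x\cdot\nabla$ and $L_j=t\partial_j+x_j\partial_t$ for $1\le j\le n$. From the fields of [9] we select
$$
Z=\{\partial_t,\partial_1,\dots,\partial_{n-1},L_1,\dots,L_{n-1},S\},\qquad \Gamma=Z\cup\{\partial_n\}.
$$
The fields $Z$ are tangent to the boundary. The boost $L_n$ belongs to neither family. We write $Z^\alpha$ for an arbitrary product of $|\alpha|$ fields from $Z$, and $|Z^{\le k}f|=\sum_{|\alpha|\le k}|Z^\alpha f|$. The same notation applies to $\Gamma$.

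Let $\tilde Z^\alpha$ and $\hat Z^\alpha$ be obtained from $Z^\alpha$ by replacing $S$ with $S-1$ and $S+1$, respectively. The shift $S-1$ is used in [18], and the pair $S\mp1$ is used in [2] to commute with a scale-invariant damping term. We have
$$
\Box(S-1)=(S+1)\Box,\qquad B(S-1)=SB,\qquad [\Box,L_j]=0,\qquad [B,L_i]=\partial_i\quad(i<n).
$$
Moreover, every commutator $[\partial,\Gamma]$ is a constant linear combination of the fields $\partial$. It follows by induction that
$$
\Box\tilde Z^\alpha=\hat Z^\alpha\Box,\qquad |B\tilde Z^\alpha f-Z^\alpha Bf|\lesssim|Z^{\le|\alpha|-1}\partial f|,\qquad \sum_{|\alpha|\le k}|\partial\tilde Z^\alpha f|\sim|Z^{\le k}\partial f|. \tag{2.8}
$$

### 2.3 Useful inequalities

Put $y=x/t$ and $\lambda=\sqrt{1-|y'|^2}$, and define
$$
\theta=\lambda^2+y_n .
$$
Within $\{x_n\ge0,\ r\le t\}$, this weight vanishes exactly on the glancing set $\{x_n=0,\ r=t\}$.

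**Lemma 2.3.** *In $\mathcal C$ we have $t^{-1}\le(t-r)/t\le\theta\le2$. For every $\alpha$,*
$$
|\Gamma^\alpha y|\lesssim1,\qquad|\Gamma^\alpha t^{-1}|\lesssim t^{-1},\qquad|\Gamma^\alpha\theta|\lesssim\theta .
$$

*Proof.* The bounds on $\theta$ follow from $1-r/t\le\lambda^2\le1$ and $0\le y_n\le1$. We have $Sy=0$ and $St^{-1}=-t^{-1}$. For $i<n$,
$$
L_iy_j=\delta_{ij}-y_iy_j,\qquad L_it^{-1}=-y_it^{-1},\qquad L_i\lambda=-y_i\lambda,\qquad L_iy_n=-y_iy_n. \tag{2.9}
$$
A derivative $\partial$ of a polynomial in $(y,t^{-1})$ is $t^{-1}$ times another such polynomial. Hence $\Gamma$ preserves this polynomial ring, the ideal generated by $t^{-1}$, and the ideal generated by $\lambda^2,y_n,t^{-1}$. Each of the last three functions is at most $\theta$. ∎

**Lemma 2.4 (Weighted Sobolev inequality).** *Let $f(t,x)$ be smooth for $x_n\ge0$ and supported in $\mathcal C$. For every $s\in\mathbb R$,*
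$$
|f(t,x)|\lesssim t^{-\frac{n-1}2}\,\theta^{s-\frac12}\,\|\theta^{-s}\Gamma^{\le n}f(t)\|\qquad\text{in }\mathcal C.
$$

*Proof.* By Lemma 2.3, we may replace $f$ by $\theta^{-s}f$ and assume $s=0$. By continuity, it suffices to consider a point with $x_n>0$. At fixed $t$, this point lies on a half-ellipsoid
$$
\Sigma=\{y_n=\zeta\lambda,\ |y'|<1\},\qquad 0<\zeta<1.
$$
Uniformly in $\zeta$, the area element of $\Sigma$ in $x$-space is
$$
dA=t^{n-1}\big(\lambda^4+y_n^2|y'|^2\big)^{1/2}\lambda^{-2}dy'\sim t^{n-1}\theta\,\lambda^{-2}dy' .
$$
By (2.9), the fields $Y_i=L_i-y_iS$, $i<n$, annihilate $t$ and $y_n/\lambda$. They are thus tangent to $\Sigma$, where they act as $\partial_{y_i}-y_i\,y'\cdot\nabla_{y'}$. We claim that
$$
t^{n-1}\theta\,|f(t,x)|^2\lesssim\int_\Sigma|Z^{\le n-1}f|^2\,dA. \tag{2.10}
$$

If $|y'|\le\frac12$, this is the Sobolev inequality on the ball $|y'|\le\frac34$, where the $Y_i$ form a frame and $\theta\sim1$.

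If $|y'|\ge\frac12$, write $y'=\omega\tanh\eta$ with $\omega\in\mathbb S^{n-2}$. Then $\partial_\eta=\sum_i\omega_iY_i$, the rotations of $\mathbb S^{n-2}$ are $y_iY_j-y_jY_i$, and $\lambda^{-2}dy'\sim d\eta\,d\omega$. Let $\eta_0$ be the value of $\eta$ at our point. Since $\lambda=1/\cosh\eta$, the weight $\theta=\lambda^2+\zeta\lambda$ varies by a bounded factor on $[\eta_0,\eta_0+1]\times\mathbb S^{n-2}$. The Sobolev inequality on this cylinder gives (2.10).

Finally, a line parallel to a coordinate axis meets $\Sigma$ at most twice. If $\mathbf n$ is the unit normal of $\Sigma$ and $\psi$ has compact support, then
$$
\int_\Sigma\psi^2dA\le\sum_j\int_\Sigma\psi^2|\mathbf n_j|\,dA\le2\sum_j\int_{\mathbb R^n_+}|\partial_j(\psi^2)|\,dx\lesssim\|\psi\|\,\|\nabla\psi\|.
$$
Applying this to the right side of (2.10) proves the lemma. ∎

The next lemma passes a weight from a function to its derivatives.

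**Lemma 2.5 (Weighted interpolation).** *Let $N\ge2$, and let $f$ be smooth for $t_0\le t\le T$, $x_n\ge0$, and supported in $\mathcal C$. Suppose that $\|\theta^{-1}f(t)\|+\|Z^{\le N}f(t)\|\le\Lambda$ on $[t_0,T]$. Then, with a constant independent of $T$,*
$$
\big\|\theta^{-1+\frac{k+1}N}Z^{\le k}f(\tau)\big\|\lesssim\Lambda\qquad(0\le k\le N,\ \ t_0\le\tau\le T).
$$

*Proof.* If $k=N$ or $\tau\le2t_0$, this follows from $t^{-1}\le\theta\le2$. Let $\tau\ge2t_0$ and set
$$
\|\psi\|_*^2=\frac1\tau\int_{\tau/2}^\tau\|\psi(t)\|^2dt,\qquad s_k=1-\frac kN,\qquad m_k=\|\theta^{-s_k}Z^{\le k}f\|_* .
$$
We claim that
$$
m_k^2\le C\,m_{k-1}m_{k+1}\qquad(1\le k\le N-1). \tag{2.11}
$$
Let $\psi=Z^\alpha f$ with $|\alpha|\le k-1$. We must bound the contributions of $\psi$ and of $X\psi$, $X\in Z$, to $m_k^2$. Since $2s_k=s_{k-1}+s_{k+1}$, the Cauchy–Schwarz inequality handles $\psi$.

Consider $X=S$. In the coordinates $(\log t,y)$, $S$ is differentiation in the first variable and $\theta$ depends only on $y$. Also $\tau^{-1}dt\,dx\sim\tau^nd(\log t)\,dy$. On an interval of length $\log2$,
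$$
\|\psi'\|_{L^2}^2\lesssim\|\psi\|_{L^2}\big(\|\psi\|_{L^2}+\|\psi''\|_{L^2}\big).
$$
Multiplying by $\theta^{-2s_k}$ and integrating in $y$ gives $\|\theta^{-s_k}S\psi\|_*^2\lesssim m_{k-1}m_{k+1}$.

For any other $X\in Z$, put $Y=X-t^{-1}(Xt)S$, so that $|X\psi|\le|Y\psi|+|S\psi|$. The field $Y$ is $\partial_i$, $Y_i$ or $-y\cdot\nabla$. It is tangent to the time slices and to the boundary, its divergence is bounded in $\mathcal C$, and $|Y\theta|\lesssim\theta$. Integration by parts gives
$$
\int\theta^{-2s_k}|Y\psi|^2dx\lesssim\int\theta^{-2s_k}|\psi|\big(|Y\psi|+|Y^2\psi|\big)dx\lesssim\|\theta^{-s_{k-1}}\psi\|\,\|\theta^{-s_{k+1}}Z^{\le2}\psi\|.
$$
Averaging in time proves (2.11).

By (2.11), the sequence $C^{k^2/2}m_k$ is log-convex. Hence $m_k\lesssim m_0+m_N\lesssim\Lambda$ for all $k$. The embedding $H^1\subset L^\infty$ in the variable $\log t$ now gives $\|\theta^{-s_{k+1}}Z^{\le k}f(\tau)\|\lesssim m_{k+1}\lesssim\Lambda$. ∎

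## 3. Reduction to a bootstrap argument

### 3.1 Main result in the reformulated problem

Fix an integer $N\ge\max\{10(n+2),s_0\}$, with $s_0$ from Theorem 2.1.

**Theorem 3.1.** *Assume (2.4), and let $t_0\ge2$. There are $\epsilon_0,c_0>0$ with the following property. Take smooth compatible data for (2.3) at $t=t_0$, supported in $r\le t_0-1$, with*
$$
\sum_{|\alpha|\le N}\|\partial^\alpha\partial u(t_0)\|\le\epsilon\le\epsilon_0,
$$
*where time derivatives are computed from the equation. Then the solution is smooth for $t_0\le t<T_\epsilon$, with $T_\epsilon$ as in (1.5). It is supported in $\mathcal C$, and*
$$
|\partial u|\lesssim\epsilon\,t^{-\frac{n-1}2}\theta^{\frac25},\qquad\int_{t_0}^{T_\epsilon}\!\!\int|\partial u|^2dx'dt\lesssim\epsilon^2. \tag{3.1}
$$

*Proof of Theorem 1.1.* In this proof, $(t,x)$ are the physical coordinates and $(\tilde t,\tilde x)$ are those of (2.2). Apply Theorem 2.1(i) with $j=N+1$ and with a large $\tau$, independent of $\epsilon$, to be fixed below.

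*Step 1: the upstream perturbation disappears.* Put $T_0=(R+1)/(q_--c_-)$. For small $\epsilon$, we have $|\sigma|<1$ and $|\partial\sigma|\ll q_--c_-$. Take a point ahead of the front with $t\ge T_0$, and consider its backward sound cone for the constant upstream state. This cone stays ahead of the front and meets $t=0$ inside $\{x_n\le-R\}$. By the usual domain of dependence property, $\Phi^-=q_-x_n$ there. So the reduction of Section 2.1 applies for $t\ge T_0$.

*Step 2: data on a tilted plane.* On the support of $u$, we have $|x'|,z\le R+1+Kt$. Hence $\ell\le C_1(1+t)$ there, with $C_1\ge c_+\beta$ independent of $\tau$. Put $\ell_0=C_1(2+T_0)$. In the region $\ell\ge\ell_0$, the function $u$ vanishes for $T_0\le t<T_0+1$, and we extend it by zero to $t<T_0$.

Then $u$ is a smooth, compactly supported solution of (2.3) in the slab $\ell_0\le\ell\le c_+\beta\tau$. Its data on $\ell=\ell_0$ are therefore compatible, and they have size $O(\epsilon)$. Choose the constant in (2.2) so that this plane is $\tilde t=t_0$ and the data are supported in $|\tilde x|\le t_0-1$. Neither $\ell_0$ nor $t_0$ depends on $\tau$.

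*Step 3: continuation.* Theorem 3.1 continues $u$ up to a time $\tilde T$ of the form (1.5). By uniqueness, the continuation agrees with $u$ in the slab. It is supported in the cone $|\tilde x|\le\tilde t-1$, where (2.2) gives
$$
(1-q_+/c_+)\,\tilde t\le c_+\beta t+\text{const}\le\tilde t .
$$
Fix $\tau$ so large that the part of the cone beyond the slab lies in $t>T_0$. In that part, $\tilde t\sim1+t$. Extending $u$ by zero outside the cone thus defines it for all $t<c\tilde T$, with some $c>0$.

Since $|\partial u|$ is small, the hodograph transformation can be inverted. Together with $\Phi^-=q_-x_n$, this gives a single-shock solution. After decreasing $c_0$, (1.6) follows from (3.1) and Theorem 2.1(i). ∎

### 3.2 Bootstrap argument

#### 3.2.1 Energies

Write $U_k=|\Gamma^{\le k}\partial u|$. We use the energy, the boundary dissipation and one auxiliary energy:
$$
E_k(t)=\|U_k(t)\|,\qquad D_k(t)^2=\int_{t_0}^t\!\int U_k^2\,dx'ds,\qquad A(t)=\|\partial L_nu(t)\| .
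$$
We set $U_{-1}=D_{-1}=0$. Initially, $E_N(t_0)+A(t_0)\lesssim\epsilon$.

#### 3.2.2 Bootstrap procedure

Let $M$ be a large constant. We consider $\epsilon$ and $T$ with
$$
M^3\epsilon\,\big(1+\mathcal I(T)\big)\le1,\qquad \mathcal I(T)=\int_{t_0}^Ts^{-\frac{n-1}2}ds. \tag{3.2}
$$
In particular, $M\epsilon\le M^{-2}$ is small. Implicit constants may depend on $n,N,t_0,g,h,\kappa$, but not on $M,\epsilon,T$. The bootstrap assumption is
$$
\boxed{E_N(t)+A(t)\le M\epsilon\qquad(t_0\le t\le T).} \tag{3.3}
$$

**Lemma 3.1 (Bootstrap lemma).** *If $M$ is large enough, then (3.2) and (3.3) imply $E_N+A\le\frac12M\epsilon$ on $[t_0,T]$.*

*Proof of Theorem 3.1.* Fix such an $M$. By Lemma 3.1 and continuity, (3.3) holds as long as the solution exists and (3.2) is satisfied. Under (3.3), Theorem 2.1(ii) extends the solution by one unit of time. So the solution exists up to every $T$ satisfying (3.2).

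Now $\mathcal I(T)\le2\sqrt T$ if $n=2$, $\mathcal I(T)\le\log T$ if $n=3$, and $\mathcal I(T)\le2$ if $n\ge4$. This gives (1.5). The support property is Lemma 2.2. The bounds (3.1) are proved in Lemmas 4.3 and 5.1. ∎

In Sections 4–6 we assume (3.2) and (3.3) and prove Lemma 3.1.

## 4. Forcing estimate

The ordinary Sobolev inequality gives $U_{N-n}\lesssim M\epsilon$, and $N-n\ge(N+1)/2$. Let $f$ be smooth with $f(0)=0$. The chain rule and the Leibniz rule then give, for $k\le N$,
$$
|\Gamma^{\le k}f(\partial u)|\lesssim U_k,\qquad |\Gamma^{\le k}h(\partial u)|+|\Gamma^{\le k-1}\Box u|\lesssim\sum_{i+j\le k}U_iU_j\lesssim M\epsilon\,U_k. \tag{4.1}
$$
Here we used $\Box u=-H^{\mu\nu}\partial_\mu\partial_\nu u$, where $H=g(\partial u)-g(0)$.

**Lemma 4.1.** *For $k\le N$, we have $U_k\lesssim|Z^{\le k}\partial u|$ pointwise, up to and including the boundary.*

*Proof.* Commute all plain derivatives to the left. Then $U_k$ is bounded by a sum of terms $|\partial^{\alpha'}\tilde Z^\alpha u|$ with $|\alpha'|\ge1$ and $|\alpha'|+|\alpha|\le k+1$. If $\partial^{\alpha'}$ contains $\partial_n$ at most once, the term is $\lesssim|Z^{\le k}\partial u|$ by (2.8).

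Otherwise, substitute $\partial_n^2=\partial_t^2-\Delta'-\Box$. This removes two normal derivatives, with an error bounded by $|\Gamma^{\le k-1}\Box u|$. Repeating the substitution and using (4.1), we get $U_k\lesssim|Z^{\le k}\partial u|+M\epsilon U_k$. The last term can be absorbed. ∎

The boundary condition turns the bound on $A$ into smallness near the glancing set.

**Lemma 4.2.** *We have $\|\theta^{-1}\partial u(t)\|\lesssim E_1(t)+A(t)\lesssim M\epsilon$.*

*Proof.* The function $w=Bu-h(\partial u)$ is defined in the half-space and vanishes on its boundary. Since $\partial_ju=t^{-1}L_ju-y_j\partial_tu$ for $1\le j\le n$,
$$
w=(1+\kappa y_n)\partial_tu-\kappa t^{-1}L_nu+O(|\partial u|^2).
$$
As $1+\kappa y_n\ge1$ and $|\partial u|$ is small, it follows that
$$
|\partial u|\lesssim|w|+t^{-1}\sum_{j=1}^n|L_ju| .
$$
For $r\le t/2$, we have $\theta\ge\frac34$. For $r\ge t/2$, we have both $\theta^{-1}\le2r/x_n$ and $\theta^{-1}\le t/(t-r)$. Lemmas A.1 and A.2 therefore give
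$$
\|\theta^{-1}\partial u\|\lesssim\|\partial u\|+\sum_{j<k\le n}\|\Omega_{jk}w\|+\sum_{j=1}^n\|\nabla L_ju\|,
$$
where $\Omega_{jk}=x_j\partial_k-x_k\partial_j=y_jL_k-y_kL_j$. Finally, $|L_jw|\lesssim|\partial L_ju|+|\partial u|$, so the right side is $\lesssim E_1+A$. ∎

**Lemma 4.3.** *We have*
$$
U_1\lesssim M\epsilon\,t^{-\frac{n-1}2}\theta^{\frac25}. \tag{4.2}
$$
*If $i,j\le N$ and $i+j\le N+1$, then*
$$
\|U_iU_j\|\lesssim(M\epsilon)^2t^{-\frac{n-1}2}. \tag{4.3}
$$

*Proof.* By Lemma 4.2 and (3.3), Lemma 2.5 applies to $\partial u$. Together with Lemma 4.1, it gives
$$
\big\|\theta^{-1+\frac{j+1}N}U_j\big\|\lesssim M\epsilon\qquad(j\le N). \tag{4.4}
$$
Lemma 2.4 then yields
$$
U_i\lesssim M\epsilon\,t^{-\frac{n-1}2}\,\theta^{\frac12-\frac{i+n+1}N}\qquad(i\le N-n). \tag{4.5}
$$
Since $N\ge10(n+2)$ and $\theta\le2$, the case $i=1$ gives (4.2).

For (4.3), assume $i\le j$, so that $i\le N-n$. By (4.5),
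$$
U_iU_j\lesssim M\epsilon\,t^{-\frac{n-1}2}\,\theta^{e}\,\theta^{-1+\frac{j+1}N}U_j,\qquad e=\frac32-\frac{i+j+n+2}N\ge\frac12-\frac{n+3}N>0 .
$$
Thus $\theta^e\lesssim1$, and (4.4) completes the proof. ∎

**Corollary 4.1.** *If $|\alpha|\le k\le N$, then*
$$
\|\Box_g\tilde Z^\alpha u\|\lesssim(M\epsilon)^2t^{-\frac{n-1}2},\qquad\text{and}\qquad|B\tilde Z^\alpha u|\lesssim U_{k-1}+M\epsilon\,U_k\quad\text{on }x_n=0 .
$$

*Proof.* By (2.8),
$$
\Box_g\tilde Z^\alpha u=H^{\mu\nu}\partial_\mu\partial_\nu\tilde Z^\alpha u-\hat Z^\alpha(H^{\mu\nu}\partial_\mu\partial_\nu u).
$$
The terms with $|\alpha|+2$ derivatives on one factor of $u$ cancel. By (4.1), the remaining terms are bounded by products $U_iU_j$ with $i,j\le k$ and $i+j\le k+1$. So (4.3) gives the first bound.

Since the fields $Z$ are tangent to the boundary, $Z^\alpha Bu=Z^\alpha h(\partial u)$ there. The second bound follows from (2.8) and (4.1). ∎

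The last estimate of this section controls the cubic boundary terms of Section 6.

**Lemma 4.4.** *Let $W=t|\partial^2u|+|\partial u|$. Then*
$$
\int|\partial u|\,W^2dx'\lesssim(M\epsilon)^3t^{-\frac{n-1}2}.
$$

*Proof.* On $x_n=0$, we have $\theta=\lambda^2$ and
$$
t\theta\,\partial_t=S-\sum_{i<n}y_iL_i,\qquad t\partial_i=L_i-y_i\,t\partial_t\quad(i<n).
$$
The equation expresses $\partial_n^2u$ through second derivatives that contain a tangential derivative. Hence $W\lesssim\theta^{-1}U_1$ on the boundary. By (4.2),
$$
\int|\partial u|W^2dx'\lesssim\int\theta^{-2}U_1^3\,dx'\lesssim(M\epsilon)^3\,t^{-\frac{3(n-1)}2}\,t^{n-1}\int_{|y'|<1}(1-|y'|^2)^{-\frac45}dy' .
$$
The last integral is finite. ∎

## 5. The estimate of $E_N$

**Lemma 5.1.** *We have $E_N(t)+D_N(t)\lesssim\epsilon$ on $[t_0,T]$.*

*Proof.* Let $k\le N$. Apply Lemma 2.1 with $a=a_0$ and $\phi=\tilde Z^\alpha u$, where $|\alpha|\le k$. By Corollary 4.1, (4.2) and (3.3), the last integral in (2.5) is $O((M\epsilon)^3t^{-(n-1)/2})$. Integrating in time and using (2.7), we obtain
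$$
\|\partial\phi(t)\|^2+\int_{t_0}^t\!\int|\partial\phi|^2dx'ds\lesssim\epsilon^2+\int_{t_0}^t\!\int|B\phi|^2dx'ds+(M\epsilon)^3\mathcal I(t).
$$
Sum over $\alpha$. By (2.8), Lemma 4.1 and Corollary 4.1,
$$
E_k^2+D_k^2\lesssim\epsilon^2+D_{k-1}^2+(M\epsilon)^2D_k^2+(M\epsilon)^3\mathcal I(t).
$$
The third term on the right can be absorbed. The fourth is at most $\epsilon^2$ by (3.2). Induction on $k$, starting from $D_{-1}=0$, proves the lemma. ∎

## 6. The estimate of the auxiliary energy

Set $v=L_nu$. We apply Lemma 2.1 to $\phi=v$ with the multiplier
$$
X=\partial_t-2\kappa\,\partial_n, \tag{6.1}
$$
and $P^\alpha$ now denotes the corresponding current. If $\kappa\ge\frac12$, this multiplier is not timelike. That causes no loss, because $\partial_nv$ can be estimated directly.

**Lemma 6.1.** *We have $\|\partial_nv(t)\|\lesssim\epsilon$.*

*Proof.* Define
$$
V_*=\partial_tSu-\sum_{i<n}\partial_iL_iu+(n-1)u_t=t(u_{tt}-\Delta'u)+u_t+x_nu_{tn}. \tag{6.2}
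$$
The first expression shows that $|V_*|\lesssim U_1$. Since $v_n=tu_{nn}+u_t+x_nu_{tn}$, the second shows that
$$
v_n=V_*-t\,\Box u. \tag{6.3}
$$
By Lemma 5.1 and (4.3), $\|v_n\|\lesssim\epsilon+(M\epsilon)^2t^{(3-n)/2}$. Since $t^{(3-n)/2}\lesssim1+\mathcal I(t)$, (3.2) gives the result. ∎

On the boundary, $v=t\,\partial_nu$, so the flux $P^n$ contains terms of size $t^2|\partial^2u|^2$. These are not controlled by $D_N$. The coefficient $2\kappa$ in (6.1) is chosen to make them cancel.

**Lemma 6.2.** *We have*
$$
\Big|\int P^ndx'\Big|\lesssim\int U_2^2\,dx'+(M\epsilon)^3t^{-\frac{n-1}2}.
$$

*Proof.* All identities in this proof hold on $x_n=0$. Put $V=\kappa^{-1}tu_t$. The boundary condition gives $v=V-\kappa^{-1}t\,h(\partial u)$. Together with (6.3), this shows that
$$
|v_t-V_t|+|\nabla'v-\nabla'V|+|v_n-V_*|\lesssim|\partial u|\,W .
$$
Each of $\partial v$, $V_t$, $\nabla'V$ and $V_*$ is $O(W)$. So (2.6) with $a=2\kappa$ gives $P^n=Q+O(|\partial u|W^2)$, where
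$$
Q=V_t(\kappa V_t-V_*)-\kappa|\nabla'V|^2+\kappa V_*^2 .
$$
Lemma 4.4 bounds the error term.

We have $\kappa V_t=tu_{tt}+u_t$, so (6.2) gives $\kappa V_t-V_*=t\Delta'u$. Therefore
$$
\kappa Q=t(tu_{tt}+u_t)\Delta'u-t^2|\nabla'u_t|^2+\kappa^2V_*^2 .
$$
Let $J(t)=\frac12\int|\nabla'u|^2dx'$. Integration by parts in $x'$ yields
$$
\begin{aligned}\kappa\int Q\,dx'&=-t^2\!\int\big(\nabla'u\cdot\nabla'u_{tt}+|\nabla'u_t|^2\big)dx'-t\!\int\nabla'u\cdot\nabla'u_t\,dx'+\kappa^2\!\int V_*^2dx'\\&=-\Big(t\frac d{dt}\Big)^2J+\kappa^2\int V_*^2\,dx' .\end{aligned}
$$
For $f$ compactly supported in $x'$, we have $t\frac d{dt}\int f\,dx'=\int(S+n-1)f\,dx'$. Hence
$$
\Big|\Big(t\frac d{dt}\Big)^2J\Big|=\frac12\Big|\int(S+n-1)^2|\nabla'u|^2dx'\Big|\lesssim\int U_2^2\,dx' .
$$
Since $|V_*|\lesssim U_1$, the lemma follows. ∎

**Lemma 6.3.** *We have $A(t)\lesssim\epsilon$ on $[t_0,T]$.*

*Proof.* Since $[\Box,L_n]=0$,
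$$
\Box_gv=H^{\mu\nu}[\partial_\mu\partial_\nu,L_n]u-(L_nH^{\mu\nu})\partial_\mu\partial_\nu u .
$$
Thus $|\Box_gv|\lesssim(|\partial u|+|\partial v|)|\partial^2u|$. By (4.2) and (3.3), the last integral in (2.5) is $O((M\epsilon)^3t^{-(n-1)/2})$.

By (2.6) and Young's inequality, $P^0\ge\frac14|\partial v|^2-Cv_n^2$. Integrating (2.5) in time and using Lemma 6.2, we obtain
$$
A(t)^2\lesssim\epsilon^2+\|v_n(t)\|^2+D_2(t)^2+(M\epsilon)^3\mathcal I(t).
$$
The right side is $\lesssim\epsilon^2$ by Lemma 6.1, Lemma 5.1 and (3.2). ∎

*Proof of Lemma 3.1.* Lemmas 5.1 and 6.3 give $E_N+A\le C\epsilon$ with $C$ independent of $M$. It suffices to take $M\ge2C$. ∎

This completes the proofs of Theorems 3.1 and 1.1.

## 7. The upper bound of the lifespan

We average over a moving half-space that the front does not reach. The method goes back to Sideris [17] and Rammaha [16]. The combination of density and momentum used below also appears in [19], and convex functions with two growth rates are used in [11] to treat general $\gamma$.

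*Proof of Theorem 1.2.* Let $\varphi_0,\varphi_1$ be supported in $|x|\le R$. We use the physical time $t$ and the moving coordinate $\xi=x-q_+te_n$. Put $s=\xi_n-c_+t$. Since $\sigma\le(q_++c_+)t$, the region $s>0$ lies behind the front.

In this region, $\rho$ and $\mathbf v=\nabla\Phi^+-q_+e_n$ form a smooth solution of the Euler equations with pressure $p(\rho)=\rho^\gamma/\gamma$. The region contains the backward sound cones of its points, taken for the state $(\rho_+,0)$. By finite speed of propagation [17], $(\rho,\mathbf v)=(\rho_+,0)$ wherever $s>0$ and $|\xi|\ge R+c_+t$. The remaining part of $\{s>0\}$ satisfies $s\le R$ and $|\xi'|^2\lesssim1+t$. Its volume is therefore $\lesssim(1+t)^{(n-1)/2}$.

Set $m=\rho\,\mathbf v_n$ and
$$
U=c_+(\rho-\rho_+)+m,\qquad G=\frac{m^2}\rho+p(\rho)-p(\rho_+)-c_+^2(\rho-\rho_+).
$$
By the mass and momentum equations, $\partial_tU+c_+\partial_nU+\partial_nG$ is a divergence in $\xi'$. Hence
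$$
I(t):=\int_{s>0}s\,U\,d\xi\qquad\text{satisfies}\qquad I'(t)=\int_{s>0}G\,d\xi .
$$
Bernoulli's law and (1.7) give
$$
I(0)=-\frac{\epsilon\rho_+}{c_+}\int\big((c_+-q_+)\varphi_0+x_n\varphi_1\big)dx+O(\epsilon^2)\gtrsim\epsilon .
$$

Let $\nu=2\gamma/(\gamma+1)$, so that $1<\nu<\min\{2,\gamma\}$. The function $\Upsilon(a)=(1+a^2)^{\nu/2}-1$ is convex, and $\Upsilon(a)\sim\min\{a^2,|a|^\nu\}$. We claim that $G\gtrsim\Upsilon(U)$. The pressure part of $G$ is $\gtrsim\Upsilon(\rho-\rho_+)$. If $\rho\le2\rho_+$, then $G\gtrsim m^2$. If $\rho\ge2\rho_+$, then $G\gtrsim m^2/\rho+\rho^\gamma\ge|m|^\nu$ by Young's inequality. This proves the claim.

For $t_*\ge1$, put $\mathcal V=(t+t_*)^{(n-1)/2}$ and $F=I/\mathcal V$. Jensen's inequality and the volume bound give
$$
I'\ge c_1\mathcal V\min\{F^2,F^\nu\},
$$
with $c_1>0$ independent of $\epsilon$ and $t_*$. Fix $t_*\ge\max\{1,(n-1)/c_1\}$.

While $F\le1$, we have $-(1/I)'\ge c_1/\mathcal V$, and so
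$$
c_1\int_0^t\frac{d\tau}{\mathcal V(\tau)}\le\frac1{I(0)}\lesssim\frac1\epsilon .
$$
This stage ends by time $C\epsilon^{-2}$ if $n=2$, and by time $\exp(C/\epsilon)$ if $n=3$. Once $F\ge1$,
$$
F'\ge c_1F^\nu-\frac{n-1}{2t_*}F\ge\frac{c_1}2F^\nu .
$$
So $F$ becomes infinite within a further time that is independent of $\epsilon$. Since $F$ is finite as long as the solution exists, the theorem follows. ∎

## Appendix A. Useful lemmas

**Lemma A.1.** *If $f$ is smooth for $x_n\ge0$ and vanishes for $r\ge t-1$, then $\|f/(t-r)\|\le2\|\nabla f\|$.*

*Proof.* Along each ray from the origin,
$$
\int_0^t\frac{f^2r^{n-1}}{(t-r)^2}dr=-\int_0^t\frac{\partial_r(f^2r^{n-1})}{t-r}dr\le2\int_0^t\frac{|f||\partial_rf|}{t-r}r^{n-1}dr .
$$
Integrate over the hemisphere and apply the Cauchy–Schwarz inequality. ∎

**Lemma A.2.** *If $f$ is smooth for $x_n\ge0$, has compact support, and vanishes on $x_n=0$, then $\|rf/x_n\|\lesssim\sum_{j<k\le n}\|\Omega_{jk}f\|$.*

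*Proof.* Work on a hemisphere of fixed radius, and write $x_n/r=\sin\vartheta$. For $\vartheta\le\pi/4$, use Hardy's inequality $\int_0^{\pi/4}f^2\vartheta^{-2}d\vartheta\le4\int_0^{\pi/4}|\partial_\vartheta f|^2d\vartheta$. For $\vartheta\ge\pi/4$, the weight is bounded, and we use Poincaré's inequality for functions vanishing on the equator. The angular gradient is bounded by $\sum|\Omega_{jk}f|$. Now integrate in $r$. ∎
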